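\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem*{theo}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{df}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{st}{Step}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ml}{M^{loc}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ep}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title{Local models for ramified unitary groups\\ in arbitrary residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The singularities of integral models of Shimura varieties of PEL type are studied by means of local models \cite{RZ}. These are projective schemes over a discrete valuation ring, defined by linear algebra. When a local model is singular, one looks for a \emph{semistable resolution}: a proper morphism to it which is an isomorphism on generic fibers, and whose source is flat and regular and has a reduced special fiber with normal crossings. We decide when such a resolution exists for the unitary group of a self-dual lattice over a ramified quadratic extension.

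Let $K/K_0$ be a ramified separable quadratic extension of complete discretely valued fields, with rings of integers $R\supset R_0$ and perfect residue field $k$. Let $\Lambda$ be a self-dual hermitian $R$-lattice of rank $n=r+s$, where $r,s\geq1$. Pappas \cite{P} showed that the naive local model of signature $(r,s)$ need not be flat. We work with the closure $\Ml_{r,s}$ of its generic fiber, through which every resolution factors. For moduli descriptions of this closure in odd residue characteristic see \cite{P} and \cite{L}.

Kr\"amer \cite{K} constructed a semistable resolution by means of a moduli problem; Pappas had obtained one by blowing up. Her theorem assumes that $\operatorname{char}k\neq2$, that $s=1$, and that $\Lambda$ is the standard lattice. Zachos \cite{Z} treated $s=2$. Other vertex lattices, in small signatures, are treated in \cite{ZZ} and \cite{HLS}. Yang, Zachos and Zhao \cite{YZZ} resolve a large class of PEL local models of maximal parahoric level after a base extension, but exclude ramified unitary groups. All these results assume odd residue characteristic. In residue characteristic $2$, Yang \cite{Y} studies the local models for special parahoric subgroups in odd rank. In that characteristic, however, the stabilizer of a self-dual lattice need not be parahoric.

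We drop all three of Kr\"amer's assumptions. Let $d$ be the exponent of the different of $K/K_0$. The values $h(x,x)$ of the hermitian form on $\Lambda$ generate an ideal of $R_0$, the \emph{norm} of $\Lambda$ (cf.\ \cite{J}), which contains $\Tr(R)$. We call $\Lambda$ \emph{exceptional} if
\[
d\text{ is odd},\qquad n\text{ is even},\qquad\text{and the norm of $\Lambda$ is not }\Tr(R).
\]
The last condition forces $\operatorname{char}k=2$. Our main result is the following.

\begin{theo}
Let $R'$ be the ring of integers of a finite extension of $K$ with ramification index $e$. Then $\Ml_{r,s}\otimes_RR'$ has a semistable resolution if and only if $\Lambda$ is not exceptional or $e$ is even. In that case there is a projective one which is obtained from the Grassmannian $Gr(s,n)\otimes R'$ by blowing up smooth subschemes of the special fiber. It is equivariant for every smooth $R_0$-group scheme acting on $\Lambda$ by isometries.
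\end{theo}

For example, keep Kr\"amer's extension $K=K_0(\sqrt{\pi_0})$, with $\pi_0$ a uniformizer, and her standard lattice, but let $\operatorname{char}k=2$. In every signature, a semistable resolution over $R$ then exists if and only if $n$ is odd. For even $n$, any ramified quadratic extension of $R$ suffices. We do not give a moduli interpretation of the resolution, and we do not consider lattices that are not self-dual.

In section \ref{lm} we reduce the existence statement to making an ideal of minors of a symmetric matrix invertible. Blowing up ideals of minors in order of size is the method of complete quadrics. It was applied to local models by Faltings \cite{F}, and an induction on the size of the matrix is also used in \cite{YZZ}. In characteristic $2$ our matrix is not generic, because its diagonal entries are squares modulo a power of the uniformizer. In section \ref{el} we therefore border it by a linear form and grade the minors by weight. Section \ref{res} applies this twice. Section \ref{no} proves non-existence with the Serre invariant of Loeser and Sebag \cite{LS}, whose behavior under base change was studied in \cite{NS1}.

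\section{The local model}\label{lm}
Let $\pi$ be a uniformizer of $R$, with conjugate $\bar\pi$, and set
\[
\delta=\pi-\bar\pi,\qquad f=\lfloor d/2\rfloor,\qquad\eta=\pi^f.
\]
The element $\delta=2\pi-\Tr(\pi)$ has valuation $d$, and elements of $K_0$ have even valuation. Hence $\eta^2$ divides $2$, and $2/\eta^2$ is a unit if $d$ is odd. With $\pi_0=\pi\bar\pi$ we have $\Tr(R)=(\pi_0^f)$. So the norm of $\Lambda$ is $(\pi_0^a)$ for some $0\leq a\leq f$. The lattice is exceptional when $d$ is odd, $n$ is even and $a<f$.

\begin{df}
The naive local model parametrizes, over an $R$-scheme $S$, the $R$-stable subbundles $F\subset\Lambda\otimes_{R_0}\OO_S$ of rank $n$ which are totally isotropic for $\Tr(h/\delta)$ and on which $\pi\otimes1$ has characteristic polynomial $(T-\pi)^s(T-\bar\pi)^r$. The scheme $\Ml=\Ml_{r,s}$ is the schematic closure of its generic fiber.
\end{df}

Choose a basis of $\Lambda$, with Gram matrix $H\in GL_n(R)$, and put $L=R^n$. The two automorphisms of $R$ over $R_0$ give an identification
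\[
\Lambda\otimes_{R_0}R=\{(x,x')\in L\oplus L\mid x\equiv x'\bmod\delta\}.
\]
The generic fiber of $\Ml$ is $Gr(s,n)\otimes K$: a subspace $W$ corresponds to $F=W\oplus W^\perp$, the complement being taken for the pairing $x^tHx'$ (cf.\ \cite{K}, section 2). If $w$ is an $n\times s$ matrix whose columns are a basis of $W$, then in the coordinates $x$ and $z=(x-x')/\delta$ we have
\begin{equation}\label{F}
F=\{(w\alpha,z)\mid(w^tHw)\,\alpha=\delta\,w^tHz\}.
\end{equation}

\begin{lem}\label{form}
There are a symmetric bilinear form $b\equiv H\bmod\delta$ on $L$, a primitive vector $v\in L$ and a quadratic form $q$ on $L$ such that
\begin{equation}\label{sq}
b(x,x)=\ell(x)^2+\eta^2q(x),\qquad\text{where }\ell=\pi^a\ell_0,\quad\ell_0=b(v,\cdot).
\end{equation}
If $a<f$ and $n$ is odd, then $b(v,v)$ is a unit. If $\Lambda$ is exceptional, we can achieve $b(v,v)=0$.
\end{lem}
\begin{proof}
As $H^t=\bar H\equiv H\bmod\delta$, we can choose $b$. Since $\eta^2\mid2$, the existence of $q$ is a congruence modulo $\eta^2$ on basis vectors, and it involves only $\ell$ modulo $\eta$. Since $k$ is perfect and $\pi_0\equiv\pi^2\bmod\delta$, each $H_{ii}\in R_0$ is a square modulo $\eta^2$. This gives $\ell$. By the definition of $a$ we can take $\ell$ to be $\pi^a$ times a primitive form, and this gives $v$.

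Let $a<f$. Modulo $\pi$ the form $b$ is alternating on $v^\perp$. It is nondegenerate on $v^\perp$ if $b(v,v)$ is a unit, and on $v^\perp/v$ otherwise. So $b(v,v)$ is a unit exactly when $n$ is odd.

Let $\Lambda$ be exceptional. Then $b(v,v)\equiv\pi^{2a}b(v,v)^2\bmod\eta^2$ implies $\eta^2\mid b(v,v)$. Choose $v'$ with $b(v,v')=1$, so that $b(v',v')\equiv\pi^{2a}\bmod\eta^2$. Replacing $v$ by $v+c\pi^{f-a}v'$ changes $b(v,v)$ by $c^2\eta^2$ modulo $\delta$. For suitable $c$ we get $\delta\mid b(v,v)$, and we finish by changing $b$ modulo $\delta$. Neither change affects $\ell$ modulo $\eta$.
\end{proof}

We fix these data. Let $\varpi$ be a uniformizer of $R'$. Let $W\subset L\otimes\OO$ be the universal subbundle on $Gr=Gr(s,n)\otimes R'$, and set
\[
Q=b|_W,\qquad t=\ell|_W.
\]

Let $E$ be a vector bundle on a flat $R'$-scheme $X$, and let $N$ be a bilinear form on $E$ with values in $\OO_X[1/\varpi]$. We say that $N$ \emph{has a graph} if its graph on the generic fiber extends to a subbundle $\Gamma(N)\subset E\oplus E^*$. By Pl\"ucker coordinates, this means that the fractional ideal generated by all minors of $N$ is invertible. Here and below the empty minor $1$ is included. Adding a regular form to $N$ does not affect this property.

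\begin{lem}\label{map}
Let $X$ be a flat $R'$-scheme over $Gr$ on which $Q/\delta$ has a graph. Then the map from the generic fiber of $X$ to $\Ml$ extends to $X$.
\end{lem}
\begin{proof}
The form $w^tHw/\delta$ differs from $Q/\delta$ by a regular form, so it has a graph. By (\ref{F}), the preimage of this graph under the surjection of vector bundles $(\alpha,z)\mapsto(\alpha,w^tHz)$ is a subbundle extending $F$. The resulting morphism factors through $\Ml$ because $X$ is flat.
\end{proof}

\section{Symmetric matrices on semistable schemes}\label{el}
In this section $X$ is a semistable $R'$-scheme whose special fiber is given as an ordered sum $D_1+D_2+\cdots$ of smooth divisors. After a blow-up we list the strict transforms first and the exceptional divisor last. The letter $x$ denotes a closed point of the special fiber.

``Locally at $x$'' means after passing to a smooth $X$-scheme and a closed point over $x$. Thus we may adjoin variables, and we may lift elements of the residue field to \emph{constants}, that is, to elements of an unramified extension of $R'$. A \emph{monomial} is an element of $\OO_{X,x}$ dividing a power of $\varpi$. The \emph{stratum} at $x$ is the intersection of the $D_i$ through $x$. A family of regular functions is \emph{free} at $x$ if their differentials along the stratum are linearly independent at $x$.

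\begin{lem}\label{blow}
Let $\fa$ be a fractional ideal, trivial on the generic fiber. Suppose that locally at each $x$ it is an invertible ideal times $(u,\tau)$, where $u=(u_1,\dots,u_l)$ is free and $\tau$ is a monomial. Then there is a sequence $X'\to X$ of blow-ups in smooth subschemes of the special fiber such that $X'$ is semistable and $\fa\OO_{X'}$ is invertible. The sequence commutes with smooth base change, up to empty blow-ups.

If $(u,u')$ is free at $x$ and $x'$ lies over $x$, then locally at $x'$ the ideal $(u,\tau)$ has a monomial generator $\rho$ such that $(u/\rho,u')$ is free. We can take $\rho=1$ if $(u,\tau)$ is the unit ideal, and otherwise $\rho=\tau$ whenever $\tau$ is a generator.
\end{lem}
\begin{proof}
Divide $\fa$ by its divisorial part to obtain an ideal $\fb$. Outside $V(\fb)$ nothing is blown up and the assertions are clear. At a point of $V(\fb)$ we have $\fb=(u,\tau)$ with $l\geq1$. The branches of $V(\fb)$ are the smooth schemes $u=z_i=0$, where $z_i$ is an equation of $D_i$ dividing $\tau$. Take the first $D_i$ which contains an irreducible component of $V(\fb)$, and blow up the reduced union of the components that it contains. Write $\tau=z_i\tau_1$, choosing $z_i=\tau$ if possible.

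In the chart where $z_i$ generates $(u,z_i)$, the scheme is semistable, $(u/z_i,u')$ is free and $\fb=z_i\cdot(u/z_i,\tau_1)$. At a point outside this chart, say $u_1$ generates and $z_i/u_1$ vanishes. Then $z_i=u_1\cdot(z_i/u_1)$ is a product of two parameters, so the scheme is again semistable. Here $\fb=(u_1)$ and $\tau$ is not a generator. Adjoin an invertible variable $T$ and set $\rho=u_1/T$. Then $(u/\rho,u')$ is free.

Now repeat the procedure. It stops, because the sum of the multiplicities of the components of $V(\fb)$ decreases each time.
\end{proof}

Fix monomials $\ep\mid\zeta$. Let $A$ be a symmetric matrix over $\OO_{X,x}[1/\varpi]$ whose indices carry weights $1$, $0$ or $-1$. Exactly one index, called $0$, has weight $0$. The weight of a minor is the sum of the weights of its row and column indices. Let $\Phi_w(A)$ be the fractional ideal generated by the minors of weight $w$, and put
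\[
\fa_m(A)=\sum_w\kappa(m-w)\,\Phi_w(A),\qquad
\kappa(j)=\begin{cases}\zeta^j&j\geq0,\\ \ep&j<0\text{ odd},\\ 1&j<0\text{ even}.\end{cases}
\]
Let $B$ be a set of indices of weight $1$ whose block $P$ is invertible over $\OO_{X,x}[1/\varpi]$. The \emph{pivot} along $B$ is the operation
\[
A=\begin{pmatrix}P&C\\C^t&Z\end{pmatrix}\longmapsto
A^B=\begin{pmatrix}-P^{-1}&P^{-1}C\\C^tP^{-1}&Z-C^tP^{-1}C\end{pmatrix},
\]
after which the indices in $B$ have weight $-1$. By the identities of Sylvester and Jacobi, the minor of $A^B$ with rows $I$ and columns $J$ is $\pm\det(P)^{-1}$ times the minor of $A$ with rows $(I\setminus B)\cup(B\setminus J)$ and columns $(J\setminus B)\cup(B\setminus I)$. Hence
\begin{equation}\label{piv}
\fa_{m+2|B|}(A)=\det(P)\,\fa_m(A^B).
\end{equation}

Now suppose that $(\ep)$ and $(\zeta)$ are given as invertible ideals on $X$. Let $E$ be a vector bundle with a symmetric form $N$, with values in $\OO_X[1/\varpi]$, and a linear form $y$. We write $\fa_m$ for the ideals of the matrix
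$\left(\begin{smallmatrix}0&y\\y^t&N\end{smallmatrix}\right)$,
in which the basis vectors of $E$ have weight $1$.

\begin{lem}\label{inv}
The ideals $\fa_m(A)$ are unchanged by
\begin{enumerate}
\item[(a)] a change of basis among the indices of weight $1$;
\item[(b)] the substitution $A_{ij}\mapsto A_{ij}+gA_{i0}A_{0j}$ for $i,j\neq0$, if $g$ and $A_{00}$ are regular.
\end{enumerate}
For regular $\lambda$ and $\beta$, the ideals $\fa_m$ are also unchanged by
\begin{enumerate}
\item[(c)] $y\mapsto y+\zeta\lambda$, by $N\mapsto N+\zeta(y\otimes\lambda+\lambda\otimes y)$ and by $N\mapsto N+\zeta^2\beta$.
\end{enumerate}
\end{lem}
\begin{proof}
All operations are reversible, so one inclusion suffices. In (a) and (b) each new minor is a regular combination of old minors of the same weight. In (c) a new minor of weight $w$ lies in $\sum_{j\geq0}\zeta^j\Phi_{w-j}$, and we have $\zeta\kappa(j)\in(\kappa(j+1))$ for all $j$.
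\end{proof}

In particular the $\fa_m$ are defined on all of $X$, even if $(N,y)$ is only given up to $(g^2N,gy)$ for local units $g$. We also allow the variant without $y$ and without the index $0$. Then we use only even $m$, there is no $\ep$, and $\zeta^2$ stands for an arbitrary monomial.

\begin{pro}\label{elim}
Suppose that locally at each $x$ there is an orthogonal decomposition $E=E_1\perp E_2$ such that $N|_{E_1}$ has a regular inverse and $N|_{E_2}$ and $y/\ep$ are regular. Suppose that in some basis of $E_2$ one of the following holds.
\begin{enumerate}
\item[(I)] There is no $y$, and the $N_{ij}$ with $i\leq j$ are free.
\item[(II)] The $y_i/\ep$ together with the $N_{ij}$, $i\leq j$, are free.
\item[(III)] The $y_i/\ep$ together with the $N_{ij}$, $i<j$, are free, and $N_{ii}\equiv y_i^2\bmod\zeta^2$. Moreover $\operatorname{char}k=2$, $\zeta^2\mid2$, $E_1=0$, and $\ep$ is $1$ or a nonunit.
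\end{enumerate}
Then lemma \ref{blow} applies successively to the $\fa_m$ for $1\leq m\leq2\rk E$. On the resulting scheme, $N/\zeta^2$ has a graph in cases (I) and (III), and
$\left(\begin{smallmatrix}0&y/\zeta\\y^t/\zeta&N/\zeta^2\end{smallmatrix}\right)$
has a graph in case (II). In case (III) the form $y/\zeta$ is regular on $\Gamma(N/\zeta^2)$.
\end{pro}
\begin{proof}
We follow a point through the blow-ups, keeping track of a matrix $A$ and of monomials $\theta,\mu$. We write $y_i$ and $N_{ij}$ for the current entries of weight $1$ and $2$, and put
\[
\sigma(2j)=\mu^j,\qquad\sigma(2j+1)=\theta\mu^j.
\]
At the start of each round the following will hold.
\begin{enumerate}
\item[(1)] We have $\theta\mid\zeta$, $\mu\mid\theta^2$ and $\ep\in(\sigma(-1))$. Every entry of weight $w$ lies in $(\sigma(w))$.
\item[(2)] The ideal $\fa_m(A)$ is invertible for $m\leq0$, and $\fa_{-1}(A)=(\sigma(-1))$.
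\item[(3)] The $y_i/\theta$ and $N_{ij}/\mu$ are free. In case (III) this refers to $i<j$, and in addition $N_{ii}\equiv y_i^2\bmod\zeta^2$ and $\theta^2/\mu$ is $1$ or a nonunit.
\end{enumerate}
To begin, pivot along a basis of $E_1$ and take $\theta=\ep$ and $\mu=1$. By (\ref{piv}), the $\fa_m(A)$ always agree with the global ideals up to a shift of $m$ and an invertible factor. In case (I), omit step 1 and everything of odd weight, and read $\theta^2=\zeta^2$.

The ideal $\fa_m(A)$ is generated by sums of products of total weight $m$. The \emph{factors} of these products are entries of $A$, the element $\zeta$ in weight $1$, and elements $\kappa(j)$ in weight $j<0$. By (1), a factor of weight $w$ lies in $(\sigma(w))$, and $\sigma(w)\sigma(w')\in(\sigma(w+w'))$. So
\[
\fa_m(A)\subset(\sigma(m)).
\]
This gives (2) at the beginning, when $\kappa(m)=\sigma(m)$ for $m\leq0$.

Call a factor of weight $w$ \emph{sharp} if it generates $(\sigma(w))$. If $\fa_m(A)=(\sigma(m))$ for an odd $m$, then some product generates this ideal, and all its factors are sharp. Hence there is a sharp factor of odd weight. We may take it to be $\zeta$ or some $y_i$, in weight $1$, or $\ep$ or some entry $A_{0l}$, in weight $-1$.

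\setcounter{st}{0}
\begin{st}
We claim that
\begin{equation}\label{a1}
\fa_1(A)=(\zeta,\ y_i,\ \theta N_{ij}/\mu).
\end{equation}
A product of weight $1$ has a factor of weight $1$ or $2$, so (1) gives the inclusion $\subset$. Clearly $\zeta,y_i\in\fa_1(A)$. By (2) there is a sharp factor of odd weight. If it is $\zeta$ or $y_i$, then $\theta\in\fa_1(A)$. If it is $\ep$, we use $\ep N_{ij}\in\fa_1(A)$. If it is $A_{0l}$, we use the minor $A_{0l}N_{ij}-y_jA_{il}$ of weight $1$. This proves (\ref{a1}).

Thus $\fa_1(A)=\theta\cdot(y_i/\theta,\,N_{ij}/\mu,\,\zeta/\theta)$, and in case (III) the diagonal entries can be omitted. Apply lemma \ref{blow} and replace $(\theta,\mu)$ by $(\rho\theta,\rho\mu)$. Then (1) and (3) persist, and $\fa_1(A)=(\theta)$.
\end{st}
\begin{st}
We claim that $\fa_2(A)=(N_{ij},\theta^2)$. A product of weight $2$ has a factor of weight $2$ or two factors of weight $1$, which gives $\subset$. Conversely $N_{ij}\in\fa_2(A)$, and one of the generators in (\ref{a1}) generates $(\theta)$. If it is $\zeta$, we use $\zeta^2\in\fa_2(A)$. If it is $y_i$, we use the minor $A_{00}N_{ii}-y_i^2$. Otherwise some $N_{ij}$ generates $(\mu)$, which contains $\theta^2$.

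Thus $\fa_2(A)=\mu\cdot(N_{ij}/\mu,\,\theta^2/\mu)$, and in case (III) the diagonal entries can again be omitted. Apply lemma \ref{blow} with $u'=(y_i/\theta)$ and replace $\mu$ by $\rho\mu$. Then (1) and (3) persist, and $\fa_2(A)=(\mu)$.
\end{st}
\begin{st}
If $\zeta/\theta$ and $\theta^2/\mu$ are both units, then $\fa_m(A)=(\zeta^m)$ for all $m\geq0$, and we stop. Suppose they are not. Let $\bar N$ and $\bar y$ be the values of $N/\mu$ and $y/\theta$ at our point.

We may assume $\bar N\neq0$. Indeed, if $\bar N=0$, then $\theta^2/\mu$ is a unit by step 2, so $\zeta/\theta$ is not. The inclusion $\subset$ in (\ref{a1}), which uses only (1), then shows $\bar y\neq0$. In case (III) this contradicts $N_{ii}\equiv y_i^2$. In case (II) we apply lemma \ref{inv}(b) with $g=\mu/\theta^2$. This preserves (1) and (3) and replaces $\bar N$ by $\bar y\otimes\bar y$.

Next, (3) is preserved by constant changes of basis among the indices of weight $1$. This needs an argument only in case (III). The congruence is preserved because $\zeta^2\mid2$. On the stratum, $N_{ii}/\mu$ equals $0$ if $\theta^2/\mu$ is a nonunit, and $(y_i/\theta)^2$ otherwise. So its differential vanishes. Freeness therefore says that $d(y/\theta,N/\mu)$ maps onto the pairs consisting of a vector and an alternating matrix, and this condition does not depend on the basis.

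Hence we may assume that $\bar N$ is block diagonal with an invertible block on a set $B$ of one or two indices. Let $P$ be the corresponding block of $N$.
\end{st}
\begin{st}
Suppose $|B|=2$. Then $\fa_4(A)=(\det P)=(\mu^2)$, and we claim that $\fa_3(A)=(\theta\mu)$. As $\fa_1(A)=(\theta)$, there is a sharp factor of odd weight. If $\zeta$ is sharp, some $\zeta N_{ij}$ generates $(\theta\mu)$. If $\bar y\neq0$, some row of $\bar N$ is not proportional to $\bar y$, and a $2\times2$ minor generates $(\theta\mu)$. Otherwise $\bar y=0$, and $\ep$ or an entry $A_{0l}$ of weight $-1$ is sharp. Then $\ep\det P$, or the minor with rows $\{0\}\cup B$ and columns $\{l\}\cup B$, generates $(\theta\mu)$.

For either size of $B$, replace $A$ by $A^B$. The formula for the pivot gives (1), and (\ref{piv}) gives (2). The new entries of positive weight are
\[
N_{ij}-N_{iB}P^{-1}N_{Bj}\qquad\text{and}\qquad y_i-N_{iB}P^{-1}y_B.
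\]
Since $\bar N_{iB}=0$, after division by $\mu$ and $\theta$ their differentials are $d(N_{ij}/\mu)$ and $d(y_i/\theta)$ plus a combination of the $d(N_{iB}/\mu)$. So they are free. They are the values of the old $N$ and $y$ on a basis of the orthogonal complement of $B$, so the congruence in case (III) persists too. Thus (3) holds and the next round can start.
\end{st}

The process ends in step 3, or when no index of weight $1$ is left. Then all $\fa_m$ with $m\leq2\rk E$ are invertible. For $m=2\rk E$ we have $\fa_m=\zeta^m\sum_w\zeta^{-w}\Phi_w$, which proves the assertions in cases (I) and (II).

In case (III) we have only changed bases and pivoted. At the end every entry of weight $w$ lies in $(\zeta^w)$, because $\sigma(w)\in(\zeta^w)$ for $w\leq0$. So a pivot of
$\left(\begin{smallmatrix}0&y/\zeta\\y^t/\zeta&N/\zeta^2\end{smallmatrix}\right)$
along a set of basis vectors of $E$ is regular. Its entries with nonzero indices parametrize $\Gamma(N/\zeta^2)$, and its row $0$ expresses $y/\zeta$ in these parameters.
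\end{proof}

We need a way to check freeness. Suppose that $N$ has a graph, and put
\[
\KK_x=\Gamma(N)(x)\cap E(x).
\]
Choose a subbundle $E_1$ near $x$ with $E_1(x)\oplus\KK_x=E(x)$. As $\Gamma(N)$ is Lagrangian, the projection $\Gamma(N)\to(E/E_1)\oplus E_1^*$ is an isomorphism near $x$. Hence $N|_{E_1}$ has a regular inverse, and the sections $(w,\varphi)$ of $\Gamma(N)$ with $\varphi|_{E_1}=0$ project onto an orthogonal complement $E_2$ of $E_1$. The \emph{reduced form} $S=N|_{E_2}$ is regular and vanishes at $x$.

A first order displacement of $\Gamma(N)(x)$ in the Lagrangian Grassmannian is a symmetric form on $\Gamma(N)(x)$, and $dS$ is its restriction to $\KK_x$. Changing the trivialization of $E$, or multiplying $N$ by a unit with value $1$ at $x$, does not affect this restriction. We obtain the following principle.

\begin{rem}\label{tan}
Let $g_c$ be a family of automorphisms of $(X,E)$ preserving the $D_i$, with $c$ near $0$ in $\mathbb A^1$ and $g_0=1$. Suppose that $g_c^*N$ is a unit times $N+\beta_c$, where $\beta_c$ is regular and $\beta_0=0$. Then the curve $g_c(x)$ lies in the stratum, and the derivative of $S$ along it is the restriction of $\partial\beta_c/\partial c|_{c=0}$ to $\KK_x$.
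\end{rem}

\section{A resolution of the singularities}\label{res}
\begin{thm}\label{yes}
Suppose that $\Lambda$ is not exceptional or that $e$ is even. Then there is a sequence $\M\to Gr$ of blow-ups in smooth subschemes of the special fiber such that $\M$ is semistable and $Q/\delta$ has a graph on $\M$. The morphism $\M\to\Ml\otimes R'$ of lemma \ref{map} is a projective semistable resolution. It is equivariant for every smooth $R_0$-group scheme $\mathcal G$ acting on $\Lambda$ by isometries.
\end{thm}
\begin{proof}
\setcounter{st}{0}
\begin{st}
\emph{We give $Q/\eta^2$ a graph.} If $f=0$, put $X_1=Gr$. Let $f\geq1$, so that $\operatorname{char}k=2$. Let $Fr\to Gr$ be the bundle of bases $(w_1,\dots,w_s)$ of $W$. The functions $u_i=\ell_0(w_i)$ and $Q_{ij}=b(w_i,w_j)$, $i<j$, define a morphism from $Fr$ to an affine space $\mathbb A$.

This morphism is smooth. Indeed, a linear relation between the differentials consists of scalars $c_j$ and a symmetric matrix $(c_{ij})$ with zero diagonal such that $c_jv+\sum_ic_{ij}w_i=0$ for all $j$. This matrix has rank at most $1$. So $c_{ij}^2=c_{ii}c_{jj}=0$, and the relation is trivial.

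Apply lemma \ref{blow} successively to the ideals
\begin{equation}\label{chain}
(\ell_0|_W,\ \varpi^j),\qquad j=1,\dots,e(f-a),
\end{equation}
with $u'=(Q_{ij})_{i<j}$. This is possible: if $\rho$ is the generator obtained for one ideal, the next ideal is $\rho\cdot(u/\rho,\varpi^{j+1}/\rho)$. At the end $(t,\eta)$ is generated by $\ep=\pi^a\rho$. Now case (III) of proposition \ref{elim} applies to $(E,N,y,\zeta)=(W,Q,t,\eta)$. We get a semistable scheme $X_1$ on which $Q/\eta^2$ has a graph $\Gamma$, and $t/\eta$ is regular on $\Gamma$.

If $d$ is even, we take $\M=X_1$. In steps 2 to 5 we assume that $d$ is odd. We will use two consequences of lemma \ref{inv}(c) and of the compatibility with smooth base change.
\begin{enumerate}
\item[(i)] Call a point $g$ of $GL(L)$, with values in a smooth $R'$-scheme, \emph{admissible} if $g^*b\equiv b\bmod\eta^2$ and $g^*\ell\equiv\ell\bmod\eta$. An admissible $g$ preserves all the ideals above, so it acts on $X_1$.
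\item[(ii)] The same construction on $\mathbb A$, with $t_i=\pi^au_i$ and diagonal entries $t_i^2$, yields a scheme $\mathbb A_1$ with $Fr\times_{Gr}X_1=Fr\times_{\mathbb A}\mathbb A_1$. On this product, $\Gamma$ is the pullback of the graph on $\mathbb A_1$, translated by the diagonal matrix with entries $q(w_i)$.
\end{enumerate}
\end{st}

\begin{st}
\emph{The reduced form.} Let $x\in X_1$, and let $S$ be the reduced form of $Q/\eta^2$ at $x$. The space $\KK_x$ lies in $W(x)\cap W(x)^\perp$, where complements are now taken for $b$. We apply remark \ref{tan} to two kinds of admissible families.

The families $1+c\eta^2Y$, with $Y$ a constant matrix, show that the image of $dS$ contains the restrictions of all forms $b(Y\cdot,\cdot)+b(\cdot,Y\cdot)$. These are all symmetric forms if $\operatorname{char}k\neq2$, and all alternating forms if $\operatorname{char}k=2$.

For a constant vector $v'$ put $\psi=b(v',\cdot)$ and $g_c=1+c\,v'\otimes\psi$. Then
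\begin{equation}\label{trans}
g_c^*b=b+\bigl(2c+c^2b(v',v')\bigr)\,\psi\otimes\psi,\qquad g_c^*\ell=\ell+c\,\ell(v')\,\psi.
\end{equation}
If $\eta\mid\ell(v')$, this family is admissible by (\ref{sq}). Since $2/\eta^2$ is a unit, it contributes $\psi\otimes\psi$ to the image of $dS$. Every $\psi$ is allowed if $a=f$, and every $\psi$ with $\psi(v)=0$ is allowed in any case. Therefore:
\begin{quote}
If $a=f$, then $dS$ is surjective. If $a<f$, the image of $dS$ contains the restriction to $\KK_x$ of every symmetric form $\beta$ with $\beta(v,v)=0$. In particular $dS$ is surjective if $v\notin\KK_x$.
\end{quote}
If $a<f$ and $n$ is odd, then $b(v,v)$ is a unit, so $v\notin\KK_x$. Hence, if $\Lambda$ is not exceptional, case (I) of proposition \ref{elim} applies to $N=Q/\eta^2$ with $\zeta^2=\pi$. This gives $\M$.
\end{st}

\begin{st}
\emph{The locus $v\in\KK_x$.} In steps 3 to 5, $\Lambda$ is exceptional and $e$ is even. Put $\omega=\varpi^{e/2}$. The map $(w,\varphi)\mapsto(w,t(w)/\eta,\varphi)$ makes $\Gamma$ a subbundle of $\mathcal E=(L\otimes\OO)\oplus\OO\oplus W^*$. Let $\fr$ be the ideal generated by $\omega$ and by the coordinates of the section $(v,0,0)$ of $\mathcal E/\Gamma$. It is the unit ideal where $v\notin\KK_x$.

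Let $v\in\KK_x$. Choose constant vectors $e_1=v,e_2,\dots,e_\nu$ lifting a basis of $\KK_x$, and a constant complement $L'$ to their span. Put $W_1=W\cap L'$. Its orthogonal complement $W_2$ in $W$ has a basis with $w_i\equiv e_i\bmod L'$. Write
\[
w_1=v+\xi,\qquad t'=t(w_1)/\eta,\qquad S_{ij}=b(w_i,w_j)/\eta^2.
\]
Then $\fr=(\omega,\xi,t',S_{11},\dots,S_{1\nu})$. From $b(v,v)=0$ and (\ref{sq}) we get
\begin{equation}\label{s11}
S_{11}=t'^2+q(\xi)+(2/\eta^2)\,\pi^{f-a}\,t'.
\end{equation}
So $t'(x)=0$, and $S_{11}$ is redundant as a generator of $\fr$.

As coordinates on $L'$ take the $s$ forms $b(\cdot,w)$, for $w$ in a basis of $W$, together with constant forms which restrict to coordinates on $W(x)^\perp\cap L'$. Let $\xi'$ be the values of the latter on $\xi$. We have $b(\xi,w)\equiv-\ell_0(w)\bmod\eta^2$ for $w\in W$. The ideal $(\ell_0|_W,\omega)$ occurs in (\ref{chain}), so it has a monomial generator $\tau$. Thus
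\[
\fr=(\xi',\ t',\ S_{12},\dots,S_{1\nu},\ \tau).
\]

We claim that $\xi'$, $t'$ and the $S_{ij}$ with $i\leq j$ and $(i,j)\neq(1,1)$ form a free family. By step 2 the $S_{ij}$ in question are free. So it suffices to move $t'$ and $\xi'$ by tangent vectors on which $dS=0$.

To move $t'$, choose $v'$ with $b(v,v')=1$ and replace $c$ by $c\pi^{f-a}$ in (\ref{trans}). This family is admissible and is the identity modulo $\pi$. It does not move $\Gamma(x)$ to first order, and it changes $t/\eta$ by $c\psi$. It therefore gives $d\xi=0$, $dS=0$ and $dt'=1$.

To move $\xi'$, take a basis of $W(x)$ beginning with $e_1,\dots,e_\nu$. Move its first vector $v$ in a direction $\xi_0\in W(x)^\perp\cap L'$ and fix the others. This tangent vector of $Fr$ maps to zero in $\mathbb A$. It also kills the differentials of the diagonal entries in (ii), since the polar form of $q$ is $(2/\eta^2)(b-\ell\otimes\ell)$. By (ii) it lifts to a tangent vector of the stratum along which $\Gamma$ and $t/\eta$ are constant in the moving basis. It gives $d\xi=\xi_0$, $dS=0$ and $dt'=0$. This proves the claim.

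So lemma \ref{blow} applies to $\fr$ and gives a semistable scheme $X_2$. Locally at a point over $x$ we have $\fr=(\rho)$, and the functions $S_{1j}/\rho$ and $S_{ij}$, with $2\leq i\leq j$, are free.
\end{st}

\begin{st}
\emph{The second elimination.} On $X_2$ let $\rho$ be a local generator of $\fr$. Fix a linear form $\lambda$ on $L$ with $\lambda(v)=1$, and put
\[
E=W\cap(\OO v+\fr L),\qquad N=\frac{Q}{\eta^2\rho^2},\qquad\zeta=\omega,\qquad\ep=\frac\omega\rho,\qquad y=\ep\lambda|_E.
\]
We verify case (II) of proposition \ref{elim}. In this case the construction and the conclusion depend only on the ideals $\fa_m$. So we may first change $N$ and $y$ locally as in lemma \ref{inv}.

Where $\fr$ is the unit ideal, we have $E=W$ and $(\ep)=(\zeta)$. The reduced form is free by step 2, and we may replace the $y_i/\ep$ by new variables.

Now let $x'$ lie over a point $x$ as in step 3. Then
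\[
E=\rho W_1\perp\langle w_1,\rho w_2,\dots,\rho w_\nu\rangle.
\]
On the first summand $N$ has a regular inverse. On the second its matrix $S'$ is regular by (\ref{s11}), with
\[
S'_{11}=S_{11}/\rho^2,\qquad S'_{1j}=S_{1j}/\rho,\qquad S'_{ij}=S_{ij}\qquad(i,j\geq2).
\]
The entries other than $S'_{11}$ are free, and $S'_{ij}(x')=0$ for $i,j\geq2$. Changing $y$ modulo $\zeta$, we may assume that $y/\ep$ is the coefficient of $w_1$. There are three cases.

(a) Suppose that $S'_{1j}(x')\neq0$ for some $j\geq2$. After a constant change of basis, this holds for $j=2$ and for no larger $j$. Move the first two basis vectors into $E_1$ and pass to the orthogonal complement. On its basis, indexed by $i\geq3$, the differentials of $N$ and $y/\ep$ are $dS'_{ij}$ and $-dS'_{2i}/S'_{12}(x')$. These are independent.

(b) Suppose that $S'_{11}$ is the only entry not vanishing at $x'$. Move the first basis vector into $E_1$. On the orthogonal complement the differentials are $dS'_{ij}$ and $-dS'_{1i}/S'_{11}(x')$ for $i,j\geq2$. These are independent.

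(c) Suppose that $S'(x')=0$. It suffices to make all $S'_{ij}$, $i\leq j$, free. Indeed, $y/\ep$ is nonzero on the second summand at $x'$, so (II) then holds after passing to the bundle of bases of that summand.

If $\ep$ is a unit, we add $T\,y\otimes y$ to $N$, where $T$ is a new variable vanishing at our point. Suppose that $\ep$ is not a unit. As $\rho$ generates $\fr$, the pair $(\xi/\rho,t'/\rho)$ is nonzero at $x'$. By (\ref{s11}) and $S'_{11}(x')=0$, the vector $\xi/\rho$ is nonzero there. Choose a constant form $\psi=b(v',\cdot)$ which vanishes on $e_1,\dots,e_\nu$ but not on $(\xi/\rho)(x')\in L'$. The family (\ref{trans}) fixes $v$ and $\ell$, and changes $b$ by a form having $v$ in its kernel. So it fixes the section $(v,0,0)$ of $\mathcal E$ and preserves $\fr$, and it acts on $(X_2,E)$. The form $\psi/\rho$ is regular on $E$. At $x'$ it is nonzero on $w_1$ and zero on $\rho w_2,\dots,\rho w_\nu$. By remark \ref{tan} we obtain a tangent vector which moves $S'_{11}$ and no other entry. So the entries of $S'$ are free.

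Proposition \ref{elim} now gives a semistable scheme $\M\to X_2$.
\end{st}

\begin{st}
\emph{The form $Q/\delta$ has a graph on $\M$.} Locally there is a basis $w_1,\dots,w_s$ of $W$ such that $w_1,\rho w_2,\dots,\rho w_s$ is a basis of $E$ in which $\lambda\equiv(1,0,\dots,0)\bmod\rho$. Let $T$ be the matrix of $Q/(\eta\omega)^2$ on $W$. Up to a regular summand, the matrix in the conclusion of proposition \ref{elim} is the first of
\[
\begin{pmatrix}0&1/\rho&0\\1/\rho&T_{11}/\rho^2&T_{1j}/\rho\\0&T_{i1}/\rho&T_{ij}\end{pmatrix},
\qquad
\begin{pmatrix}T_{11}&-\rho&T_{1j}\\-\rho&0&0\\T_{i1}&0&T_{ij}\end{pmatrix}
\qquad(i,j\geq2).
\]
The pivot formula for the first two indices turns it into the second matrix, and multiplies the ideal of all minors by $\rho^2$. The second matrix is $T\oplus0$ plus a regular matrix. So $T$ has a graph, and $(\eta\omega)^2$ generates $(\delta)$.
\end{st}

\begin{st}
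\emph{Equivariance.} Over the smooth $R$-scheme $\mathcal G_R$, the universal element acts on $\Lambda\otimes_{R_0}R$ by a pair $(g,g')$ with $g\equiv g'\bmod\delta$ and $g^tHg'=H$. Hence $g^*b\equiv b\bmod\delta$. Since $\mathcal G_R$ has reduced special fiber, (\ref{sq}) gives $g^*\ell\equiv\ell\bmod\eta$. So $g$ is admissible and acts on $X_1$. It changes $Q/\eta^2$ by a multiple of $\delta/\eta^2$, so it also preserves the ideals used in step 2.

In the exceptional case these congruences give $gv\equiv v\bmod\pi$. Since $q(v)=0$, formula (\ref{sq}) for $gv$ shows that $(\ell(gv)/\eta)^2$, and hence $\ell(gv)/\eta$, vanishes modulo $\pi$. So $g$ fixes the section $(v,0,0)$ modulo $\pi$, and it preserves $\fr$ and $E$. It changes $y$ by a multiple of $\zeta$, and $N$ by $\ep^2\beta|_E$ for a regular form $\beta$ on $W$. In the basis of step 5, the entries of $\ep^2\beta|_E$ in positions $(1,1)$, $(1,j)$ and $(i,j)$ are divisible by $\ep^2$, $\ep\zeta$ and $\zeta^2$. By lemma \ref{inv} the ideals of step 4 are preserved.

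In every case the action lifts to $\M$. The morphism to $\Ml\otimes R'$ is equivariant because it is so on the generic fiber, where it is an isomorphism. It is projective because $\M$ is.\qedhere
\end{st}
\end{proof}

\begin{rem}
Let $s=1$ and $R'=R$. If $\operatorname{char}k\neq2$, then $\M$ is the blow-up of $\mathbb P^{n-1}_R$ along the quadric of isotropic lines in the special fiber. This is Kr\"amer's model. If $\operatorname{char}k=2$, that quadric is a double hyperplane or the whole special fiber. Step 1 then blows up the hyperplane $\ell_0=0$ of the special fiber, and repeats this on the strict transform of $\ell_0=0$, for a total of $f-a$ blow-ups.
\end{rem}

\section{The obstruction in the exceptional case}\label{no}
\begin{thm}\label{none}
If $\Lambda$ is exceptional and $e$ is odd, then $\Ml\otimes R'$ has no semistable resolution, whether equivariant or not.
\end{thm}

After an unramified base change we may assume that $k$ is algebraically closed. Interchanging the two copies of $L$ interchanges $r$ and $s$ and replaces $H$ by $H^t$, so we may also assume $2s\leq n$.

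Let $\mathfrak X$ be a smooth, separated, quasi-compact rigid space over the fraction field of $R'$. A \emph{weak N\'eron model} of $\mathfrak X$ is a smooth separated formal $R'$-scheme of finite type, together with an open immersion of its generic fiber into $\mathfrak X$ which is bijective on rational points. We use the following result.

\begin{thm}[Loeser--Sebag]
The Euler characteristic with compact support of the special fiber of a weak N\'eron model depends only on $\mathfrak X$.
\end{thm}
\begin{proof}
See \cite{LS}, section 4.5, and \cite{NS2}, Theorem-Definition 5.4, for mixed characteristic.
\end{proof}

Let $x_0\in\Ml(k)$ and let $U$ be an open neighborhood of $x_0$. Apply this result to the generic fibers of the formal completions of $U\otimes R'$ and of $(U\setminus\{x_0\})\otimes R'$, and subtract. We see that the Euler characteristic of the fiber over $x_0$, in a weak N\'eron model mapping to $U\otimes R'$, is independent of the model. We denote it by $\chi(x_0,R')$.

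\begin{pro}\label{chi}
If $\Lambda$ is exceptional, there is a point $x_0$ such that, for every $R'$,
\[
\chi(x_0,R')=\begin{cases}0&\text{if $e$ is odd},\\1&\text{if $e$ is even}.\end{cases}
\]
\end{pro}
\begin{proof}
Consider the open subscheme of $\Ml$ where $F$ is a graph $x=\Theta z$ and $\Theta$ has rank at least $s$. By (\ref{F}), on the generic fiber
\[
\Theta=w\,(w^tHw/\delta)^{-1}\,w^tH.
\]
By flatness, the image of $\Theta$ is a subbundle $W$ of rank $s$ everywhere, and $w^tHw/\delta$ is regular and invertible. Conversely, these data determine $\Theta$. Write $H=b+\delta H_1$. Our open subscheme is therefore the closure of the generic fiber in the scheme of pairs $(W,T)$, where $T$ is a symmetric form on $W$ such that
\[
Q=\delta T\qquad\text{and}\qquad T+H_1|_W\text{ is invertible}.
\]

Choose $v'$ with $b(v,v')=1$. Then $b(v',v')=\pi^{2a}\gamma$ for a unit $\gamma$. On the orthogonal complement of $\langle v,v'\rangle$, formula (\ref{sq}) shows that $b(x,x)=2q_1(x)$ for a quadratic form $q_1$. Its polar form $b$ is perfect, so $q_1$ is split. Choose mutually orthogonal hyperbolic pairs $e_j,e_j^*$ for $2\leq j\leq s$ in this complement. Let $L_2$, of rank $n-2s$, be the remaining orthogonal summand. Put $e_1=v$. A chart of the Grassmannian is given by
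\[
w_i=e_i+u_iv'+\sum_{j=2}^sp_{ij}e_j^*+x_i,\qquad x_i\in L_2.
\]
For $i<j$, the equation $Q_{ij}=\delta T_{ij}$ can be solved for $p_{ij}$. The diagonal equations are
\[
\pi^{2a}\gamma u_1^2+2u_1+2q_1(x_1)=\delta T_{11},\qquad
\pi^{2a}\gamma u_j^2+2p_{jj}+2q_1(x_j)=\delta T_{jj}\quad(j\geq2).
\]
Let $U$ be the part of our open subscheme which lies over this chart and on which $T_{11}$ is invertible.

Substitute $u_i=\pi^{f-a}z_i$ and divide the diagonal equations by $2$. They become quadratic in the $z_i$ with unit leading coefficient, and for $j\geq2$ they can be solved for $p_{jj}$. With $z=z_1$ and $x=x_1$, the remaining equation is
\begin{equation}\label{hyp}
\gamma'z^2+\pi^{f-a}z+q_1(x)=\pi'T_{11}.
\end{equation}
Here $\gamma'$ is a unit and $\pi'=\delta/2$ is a uniformizer of $R$. With the same open conditions on $T$, we obtain a flat scheme $Z$ which is finite over $U$ and has the same generic fiber. Choose a point of $Z(k)$ at which all $z_i$, $x_i$ and $p_{ij}$ vanish and $T$ is a general scalar matrix. Let $x_0$ be its image. The chosen point is the only one over $x_0$.

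For $0\leq j\leq e/2$, let $Z_j$ arise from $Z\otimes R'$ by replacing $(z,x)$ by $\varpi^j(z,x)$ and dividing (\ref{hyp}) by $\varpi^{2j}$.

If $j<e/2$, the special fiber of $Z_j$ has the equation $\gamma'z^2+q_1(x)=0$. It is smooth exactly where $(z,x)\neq0$. The smooth locus accounts for the $R'$-points of $Z$ at which $(z,x)$ has valuation $j$. Its fiber over $x_0$ is empty if $j=0$. Otherwise this fiber is a cone without its vertex, and has Euler characteristic $0$.

If $e$ is odd, there are no further $R'$-points, since the right side of (\ref{hyp}) has valuation exactly $e$. If $e$ is even, the remaining points are those of $Z_{e/2}$. This scheme is smooth, as its equation can be solved for $T_{11}$. Its fiber over $x_0$ is given by $\gamma'z^2+q_1(x)=\text{const}$. In characteristic $2$ the projection to $x$ is a universal homeomorphism from this fiber to $\mathbb A^{n-2s}$, so its Euler characteristic is $1$.

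The disjoint union of the formal completions of the smooth loci of the $Z_j$ is thus a weak N\'eron model, and the formula follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{none}]
Suppose that $X\to\Ml\otimes R'$ is a semistable resolution. Since $X$ is regular and proper, its smooth locus $X^{sm}$ over $U$ gives a weak N\'eron model. So $\chi(x_0,R')$ is the Euler characteristic of the fiber of $X^{sm}$ over $x_0$.

Let $R''=R'[\sqrt\varpi]$. \'Etale locally, $\varpi$ is a product $z_1\cdots z_l$ of equations of the branches of the special fiber. Hence an $R''$-point of $X$ meets either one branch or two, and in the latter case both equations have valuation $1$. A weak N\'eron model over $R''$ is therefore the disjoint union of $X^{sm}\otimes R''$ and of the dilatation of $X\otimes R''$ along the locus with exactly two branches. This dilatation has the local equation
\[
(z_1/\sqrt\varpi)(z_2/\sqrt\varpi)=1.
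\]
Its special fiber is fibered in copies of $\mathbb G_m$ over that locus, so it contributes $0$ to the Euler characteristic. We conclude that $\chi(x_0,R'')=\chi(x_0,R')$. This contradicts proposition \ref{chi}.
\end{proof}

Theorems \ref{yes} and \ref{none} together prove the theorem of the introduction.

\end{document}
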